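\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}\newcommand{\Prb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgns}{\{\pm1\}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\LPN}{\mathrm{LPN}}
\DeclareMathOperator*{\avg}{avg}

\title{Private Query Release Is Hard\\ for Marginals, Parities, and Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

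\begin{abstract}
Fitzsimons proved the square-root rate that Nikolov and Ullman conjectured for
pure-DP query release \cite{Fit26,NU21}, and Zou attained it in time polynomial
in the sizes of the universe and the workload \cite{Zou26}. For the marginals of
$d$ binary attributes, these mechanisms reach error $\alpha$ with
$O(d^2/(\eps\alpha^2))$ rows, but they take exponential time. Whether any
differentially private mechanism releases all marginals in time
$\poly(d,1/\alpha)$ is a long-standing question. We answer it negatively,
assuming a pseudorandom generator of polynomial stretch in $\mathrm{NC}^0$. For
every $c$ there is a constant $\alpha>0$ such that no polynomial-time private
mechanism with $d^c$ rows answers all marginals within $\alpha$.

Under noisy-parity assumptions, the same construction rules out every constant
error below the trivial $1/2$ for parity queries and for halfspace queries. If
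the best known attack on learning parity with noise is optimal, then releasing
the width-$k$ marginals within $8^{-k}$ has cost
\[
  d^{\,\Omega(k/\log(k\log d))},
\]
nearly matching the cost $d^{O(k)}$ of adding noise to every answer. All the
bounds apply to summaries of arbitrary form, and they hold even for $\eps=\log d$
and $\delta=1/(10n)$.

Each row of the hard database holds a small table of masked, noisy, encrypted
signs. A query decrypts one entry in each block of the table and multiplies the
results. An efficient summary can use a row only through this product, so its
answers must correlate with a large orthogonal family of functions of that row's
noise. Differential privacy forbids the correlation. The argument needs
cryptographic security for only one query at a time, which is why the queries can
be so simple.
\end{abstract}
\clearpage

\section{Introduction}

A statistical agency records $d$ binary attributes for each of $n$ people. It
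wants to publish one private summary from which anyone can later estimate the
fraction of people with a given combination of attribute values. These fractions,
called marginals, are the cells of the contingency tables of the data. There are
$3^d$ of them, so the summary cannot be a list of answers.

In symbols, a database is $x=(x_1,\ldots,x_n)$ with rows in $\sgns^d$. A query is
a map $q:\sgns^d\to\{0,1\}$, and its answer is $q(x)=\frac1n\sum_iq(x_i)$. We
study three workloads, whose queries act on a row $z$ as follows:
\[
\begin{array}{lll}
 \text{marginals:} & \ind[z_j=a_j\text{ for all }j\in J],
   & J\subseteq[d],\ a\in\sgns^J;\\[2pt]
 \text{parities:} & \ind\bigl[\prod_{j\in J}z_j=1\bigr],
   & J\subseteq[d];\\[2pt]
 \text{majorities:} & \ind[\langle w,z\rangle>0],
   & w\in\{-1,0,1\}^d.
\end{array}
\]
The \emph{width} of a marginal or parity is $|J|$. Majorities are halfspaces with
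small weights, so lower bounds for them apply to halfspace queries in general.

Sample size is not an obstacle for any of these workloads. Fitzsimons
\cite{Fit26} showed that a workload $\mathcal Q$ on a universe $\mathcal D$ can
be released under pure $\eps$-differential privacy with worst-coordinate error
\[
  O\!\left(\sqrt{\frac{\log(2|\mathcal D|)\log(2|\mathcal Q|)}{\eps n}}\right),
\]
and asked for an efficient mechanism with this rate. Zou \cite{Zou26} gave one
whose running time is polynomial in $n$, $|\mathcal D|$, and $|\mathcal Q|$. In
our setting these results use $O(d^2/(\eps\alpha^2))$ rows, and the faster of the
two takes time $2^{O(d)}$.

The remaining question is whether the time can be polynomial in $d$, the length
of a row. For marginals it has motivated a long line of algorithms
\cite{BCD07,GHRU11,HRS12,TUV12,CTUW14,DNT15}; see also
\cite{Ull13,Vad17}. The known hardness results do not answer it. They use
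queries designed to perform cryptographic decryption
\cite{DNRRV09,Ull13,KMUW18}, or require the summary to be a synthetic database
\cite{UV11}, or restrict how the mechanism reads its input \cite{GHRU11}. We show
that, under standard cryptographic assumptions, no polynomial-time mechanism
exists for any of the three workloads.

The difficulty comes from the way such lower bounds are proved. They use traitor
tracing: a row is a key, a query is a ciphertext, and evaluating the query
decrypts the ciphertext. To defeat a mechanism with $n\gg d$ rows, keys and
ciphertexts must both be much shorter than the number of users. The known schemes
of this kind decrypt by running a garbled circuit, an obfuscated program, or a
comparably involved algebraic procedure. A marginal can only test whether some
attributes have prescribed values.

We give a scheme in which decryption is a product of a few signs. Row $i$
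consists of a tag $r_i$ and a table with $h$ blocks of $D$ entries each,
\begin{equation}\label{eq:intro}
  y_{i,b,v}=\mu_{i,b}\cdot\xi_{i,b,v}\cdot\phi_{K_{b,v}}(r_i),
  \qquad b\in[h],\ v\in[D].
\end{equation}
The mask $\mu_{i,b}$ is shared by a whole block. The sign $\xi_{i,b,v}$ is
independent noise, and $\phi_{K_{b,v}}(r_i)$ is a pad generated from a secret
key. A query selects one entry per block, removes the pads, and multiplies. The
table has $hD$ entries but supports $D^h$ queries. We prove that an efficient and
accurate private mechanism needs about $D^{h/2}$ rows, as it would for that many
unrelated queries. A large constant $h$ then defeats any fixed polynomial sample
size.

\subsection{Main theorems}

A \emph{mechanism} for a workload is a pair of Boolean circuits. The first is
randomized and maps a database to a summary. The second maps a summary and the
description of a query to a number written in binary. The \emph{cost} of the
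mechanism is the total size of the two circuits, inputs included, so it is at
least $nd$. An algorithm with polynomial sample size and running time yields
circuits of polynomial cost.

The mechanism is \emph{$\alpha$-accurate} if, on every database, with probability
at least $2/3$ all its answers are within $\alpha$ of the truth. A randomized map
$M$ is $(\eps,\delta)$-differentially private \cite{DMNS06} if
\[
  \Prb[M(x)\in E]\le e^\eps\,\Prb[M(x')\in E]+\delta
\]
for all events $E$ and all $x,x'$ that differ in one row. We call a mechanism
\emph{weakly private} if its summary is $(\log d,\,1/(10n))$-differentially
private. For large $d$, this includes every pure-DP mechanism with constant
$\eps$.

Two random strings are \emph{$t$-indistinguishable} if every circuit of size at
most $t$ accepts them with probabilities that differ by at most $1/t$. For
$K\subseteq[m]$ write $\chi_K(r)=\prod_{j\in K}r_j$. Learning parity with noise,
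$\LPN(m,\eta)$, is \emph{$t$-hard} if for every $n\le t$ the string
$(r_i,\xi_i\chi_K(r_i))_{i\le n}$ is $t$-indistinguishable from a uniform one.
Here $K\subseteq[m]$ and $r_i\in\sgns^m$ are uniform, $\xi_i=-1$ with probability
$\eta$, and all are independent. In the \emph{$\ell$-sparse} variant, $K$ is a
uniform set of size $\ell$. Each statement below uses at most one of the
following assumptions.

\begin{enumerate}[label=(\Alph*),leftmargin=2.4em]
\item \emph{Local generator.} There are constants $\ell_0$ and $\tau>0$ and maps
$G_\lambda:\sgns^\lambda\to\sgns^{\lceil\lambda^{1+\tau}\rceil}$, each output of
which depends on at most $\ell_0$ inputs, such that for every $C$ and all large
$\lambda$ the output on a uniform seed is $\lambda^C$-indistinguishable from
uniform.
\item \emph{LPN.} For every $\eta\in(0,1/2)$ and $C$, $\LPN(m,\eta)$ is
$m^C$-hard for all large $m$.
\item \emph{Sparse parities.} For every $\eta\in(0,1/2)$ and $C$ there is an
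$\ell$ such that $\ell$-sparse $\LPN(m,\eta)$ is $m^C$-hard for all large $m$.
\item \emph{Subexponential LPN.} There is a $\kappa>1/2$ such that, for every
$\eta\in(0,1/2)$, $\LPN(m,\eta)$ is $2^{m^\kappa}$-hard for all large $m$.
\end{enumerate}

Goldreich's function is the usual candidate for (A) \cite{Gol00,AK19}, and a
stronger form of (A) underlies the obfuscation scheme of Jain, Lin, and Sahai
\cite{JLS21}. The best known attacks take time $2^{\Theta(m/\log m)}$ for LPN
\cite{BKW03} and $m^{\Theta(\ell)}$ for its sparse variant \cite{Val15}.
Assumptions like (D) are used in \cite{YZ16}.

\begin{theorem}[Marginals have no polynomial-time private release]
\label{thm:main}
Assume \textup{(A)}. For every integer $c\ge1$ there is a constant $\alpha>0$
with the following property. For every $C$ and all sufficiently large $d$, no
weakly private mechanism with $n\le d^c$ rows and cost at most $d^C$ is
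$\alpha$-accurate for the marginals.
\end{theorem}

In particular, no private mechanism for the marginals has cost
$\poly(d,1/\alpha)$, and none of cost $\poly(d)$ has error tending to zero. No
polynomial-time mechanism attains the square-root rate, or any rate of the form
$\poly(d)/n^{\Omega(1)}$.

For the other two workloads, answering $1/2$ to every query is essentially the
best that can be done.

\begin{theorem}[No nontrivial accuracy for parities and halfspaces]
\label{thm:const}
Fix an integer $c\ge1$ and $\gamma\in(0,1/2)$. For all sufficiently large $d$, no
weakly private mechanism of cost at most $d^c$ is $(1/2-\gamma)$-accurate for
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item the parities, assuming \textup{(B)};
\item the parities of width at most a constant $k=k(c,\gamma)$, assuming
\textup{(C)};
\item the majorities, assuming \textup{(D)}.
\end{enumerate}
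\end{theorem}

A contingency table that is accurate in total variation determines the parity of
its attributes to the same accuracy. Part (ii) therefore says that releasing all
$k$-way tables within total variation distance $0.49$ requires an exponent of $d$
that grows with $k$. The last theorem quantifies the growth when each cell must
be accurate.

\begin{theorem}[The exponent for marginals of width $k$]
\label{thm:exponent}
There are absolute constants $c_0>0$ and $d_0$ such that the following holds for
$d\ge d_0$ and $4\le k\le\sqrt d$. Let
$m=\lceil k/2\rceil\lfloor\frac12\log_2d\rfloor$ and suppose that $\LPN(m,1/4)$
is $t$-hard. Then every weakly private mechanism that is $8^{-k}$-accurate for
the marginals of width at most $k$ has cost at least
\[
  \min\bigl\{c_0\sqrt t,\ d^{k/12}\bigr\}.
\]
\end{theorem}

With $t=2^{\Omega(m/\log m)}$ the bound is $d^{\Omega(k/\log(k\log d))}$. Adding
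Laplace noise to every marginal of width at most $k$ achieves this accuracy at
cost $d^{O(k)}$. With $k=\lceil\log_2d\rceil$, Theorem~\ref{thm:exponent} also
excludes cost $\poly(d,1/\alpha)$ under (D) in place of (A).

\subsection{Construction and proof strategy}

The masks of row $i$ in \eqref{eq:intro} are uniform subject to having a
prescribed product $\sigma_i$, the \emph{label} of the row. Each noise sign has
mean $\rho$. The query indexed by $u\in[D]^h$ takes the value
\[
  s_{u,i}=\sigma_i\prod_{b=1}^h\xi_{i,b,u_b}
\]
on row $i$. An accurate summary can thus tell a database with all labels $+1$
from one with all labels $-1$, using any one query. Three steps turn this into a
violation of privacy.

\begin{enumerate}[leftmargin=2.2em]
\item \emph{Isolate one query.} The summary is computed without the keys, and
evaluating query $u$ supplies only $h$ of them. All other table entries look
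random. The masks hide the $h$ decrypted entries of a row except for their
product. The expected response is therefore nearly a function
$F_u(s_{u,1},\ldots,s_{u,n})$.

\item \emph{Find an influential row.} Changing all $n$ labels changes the
response by a constant. Along the way, some row has influence $\Omega(1/n)$ on
the average of the functions $F_u$.

\item \emph{Correlate the responses with that row.} Attach to query $u$ the score
\[
  T_u=\prod_{b=1}^h\frac{\xi_{i,b,u_b}-\rho}{1-\rho^2}.
\]
The average correlation of response and score is the influence of row $i$, up to
the error from the first step. The scores are orthogonal, so responses computed
without row $i$ have average correlation only about $D^{-h/2}$ in absolute value.
Privacy requires these two quantities to be comparable.
\end{enumerate}

\paragraph{Why one query at a time is enough.}
The correlation in the third step is a sum over queries, so its expectation can
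be evaluated one term at a time. The bound without row $i$ concerns all queries
together, but it follows from orthogonality and holds for arbitrary responses. No
cryptography is needed there. This matters because the scheme is insecure once
two queries are known: two decrypted entries of one block share a mask.

\paragraph{Why the masks are needed.}
Without masks, a response could be assembled from the $h$ column averages of the
decrypted entries. Its correlation with $T_u$ would then be of order $n^{-h}$.
The masks force all dependence on a row to pass through the full product, which
is the component that $T_u$ detects.

\paragraph{Why the queries are natural.}
With a local generator as the pad, a query is a sum of a constant number of
marginals. With a noisy parity as the pad, it is a single parity. On most rows
that parity is the sign of a polynomial of low degree, which is a majority of
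monomials.

\medskip
Sections~\ref{sec:database}--\ref{sec:scores} carry out the three steps for an
arbitrary pad. Sections~\ref{sec:main}--\ref{sec:exponent} choose the pad and the
parameters for each theorem.

\subsection{Context and comparison with prior work}

Earlier results differ from ours in the workload or in the class of mechanisms
they cover.

\begin{center}
\small
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{0.23\linewidth}
>{\raggedright\arraybackslash}p{0.38\linewidth}
>{\raggedright\arraybackslash}p{0.31\linewidth}@{}}
\toprule
Approach & Result & Scope\\
\midrule
General mechanisms \cite{BLR13,HR10,Fit26,Zou26}
 & $\poly(d,1/\alpha)$ rows suffice
 & Time exponential in $d$\\[3pt]
Polynomial approximation \cite{TUV12}
 & Cost $d^{O(\sqrt k)}$ for width-$k$ marginals
 & Constant error in each cell\\[3pt]
Synthetic data \cite{UV11}
 & Hardness for marginals of width two
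 & The summary must be a database\\[3pt]
Statistical-query barrier \cite{GHRU11}
 & Unconditional hardness for marginals
 & The mechanism reads the data through averages\\[3pt]
Traitor tracing \cite{DNRRV09,Ull13,BZ14,KMUZ16,KMUW18,GKW18}
 & Hardness for arbitrary summaries or answers
 & Queries compute a decryption circuit\\[3pt]
This paper
 & Hardness for arbitrary summaries
 & Marginals, parities, and halfspaces\\
\bottomrule
\end{tabular}
\end{center}

To our knowledge, no superpolynomial lower bound against unrestricted mechanisms
was known for any of these three workloads.

The link between traitor tracing and private release is due to Dwork, Naor,
Reingold, Rothblum, and Vadhan \cite{DNRRV09}. The work closest to ours is that
of Kowalczyk, Malkin, Ullman, and Wichs \cite{KMUW18}, which builds on
\cite{KMUZ16}. It exploits the fact that a summary is fixed before any ciphertext
is seen, so that security for two ciphertexts suffices. This gives hardness from
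one-way functions, for queries that evaluate garbled circuits. We take that
observation from them. Our table of separately encrypted entries has the shape of
the one-key functional encryption of Sahai and Seyalioglu \cite{SS10}, and the
masks are the standard private protocol for computing a parity, in the model of
Feige, Kilian, and Naor \cite{FKN94}.

Testing membership by correlating answers with a row is the method of
fingerprinting codes \cite{Tar03,BUV14,DSSUV15}. The new ingredient here is the
combination of masks with product scores. It extracts $D^h$ orthogonal tests from
$hD$ noise signs and reduces the security requirement to a single ciphertext.

The translations into natural queries come from earlier work. Ullman \cite{Ull13}
used local generators to obtain decryption by circuits of constant depth. Our
encoding of a local generator by conjunctions follows Daniely and Vardi
\cite{DV21}. Representing a typical parity by the sign of a low-degree polynomial
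goes back to \cite{ABFR94}, and it was applied to the hardness of learning
halfspaces in \cite{KKMS08,Dan16}. For the relation between noisy parities and
conjunctions in learning, see \cite{FGKP09}.

\section{Cryptographic and analytic tools}

Circuits have fan-in two. Logarithms are natural unless a base is shown, and
$\avg_u$ denotes a uniform average. All four assumptions enter through one
object.

\begin{definition}[Pad]
A \emph{pad} for $n$ rows consists of a distribution of tag sequences
$r=(r_1,\ldots,r_n)$, a distribution of keys $K$, and functions $\phi_K$ from
tags to $\sgns$. It has \emph{size $L$} if every tag has at most $L$ bits and
every $\phi_K$ has a circuit of size at most $L$. It is \emph{$(t,\rho)$-secure}
if
\[
  \bigl(r,(\xi_i\phi_K(r_i))_{i\le n}\bigr)
  \qquad\text{and}\qquad
  \bigl(r,(z_i)_{i\le n}\bigr)
\]
are $t$-indistinguishable. Here each $\xi_i$ is a sign of mean $\rho$, each $z_i$
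is a uniform sign, and $r$, $K$, and all these signs are independent.
\end{definition}

If $\LPN(m,\eta)$ or its sparse variant is $t$-hard, then $\phi_K=\chi_K$ with
uniform tags is a $(t,1-2\eta)$-secure pad of size $O(m)$ for any $n\le t$ rows.

We identify a function $F:\sgns^n\to\mathbb R$ with its multilinear extension.
Thus $\E F(s)=F(\E s)$ whenever $s$ has independent coordinates, and
$\partial_iF$ does not depend on coordinate $i$.

Appendix~\ref{app} proves four elementary facts. Lemma~\ref{lem:dp} applies the
privacy inequality to bounded functions. Lemma~\ref{lem:stretch} raises the
stretch of a local generator to any polynomial. Lemma~\ref{lem:sign} represents a
typical parity by the sign of a polynomial. Lemma~\ref{lem:counts} shows that a
weakly private mechanism needs at least $1/(2\alpha)$ rows.

\section{The masked-table database}
\label{sec:database}

Fix a $(t,\rho)$-secure pad of size $L$ for $n$ rows, with $0<\rho<1$. Fix
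integers $h\ge3$ and $D\ge2$ and a label vector $\sigma\in\sgns^n$. A \emph{cell}
is a pair $(b,v)\in[h]\times[D]$. Draw the following independently:
\begin{itemize}[leftmargin=2em,itemsep=1pt]
\item a tag sequence $r$, and a key $K_{b,v}$ for each cell;
\item for each row $i$, masks $(\mu_{i,1},\ldots,\mu_{i,h})$ uniform among the
sign vectors with product $\sigma_i$;
\item for each row and cell, a noise sign $\xi_{i,b,v}$ of mean $\rho$.
\end{itemize}
The \emph{base database} $X$ has rows $X_i=(r_i,(y_{i,b,v})_{b,v})$, where
$y_{i,b,v}$ is given by \eqref{eq:intro}. We write $\E_\sigma$ for expectation
with label vector $\sigma$, and $\E_+$ and $\E_-$ for the two constant label
vectors.

For $u\in[D]^h$, call the cells $(b,u_b)$ \emph{selected}. Let
$K_u=(K_{b,u_b})_b$ and $\xi_u=(\xi_{i,b,u_b})_{i,b}$ collect their keys and
noise. Define a sign-valued function on base rows by
\begin{equation}\label{eq:query}
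  Q_u(r,y)=\prod_{b=1}^h y_{b,u_b}\,\phi_{K_{b,u_b}}(r).
\end{equation}
The pads cancel on the rows of $X$, leaving
\begin{equation}\label{eq:value}
  Q_u(X_i)=s_{u,i}:=\sigma_i\prod_{b=1}^h\xi_{i,b,u_b}.
\end{equation}
For fixed $u$, these signs are independent over $i$, with means $\theta\sigma_i$,
where $\theta=\rho^h$.

Let $M$ be a randomized circuit that maps base databases to summaries. In the
applications, $M$ encodes each base row separately as a point of $\sgns^d$ and
then runs the given mechanism. A row-by-row encoding preserves differential
privacy. For each $u$ and each value of $K_u$, let $B_{u,K_u}$ be a circuit from
summaries to signs. The \emph{decision} for query $u$ is
\[
  A_u=B_{u,K_u}(M(X)).
\]
The decisions are \emph{reliable} if, for every $u$ and both constant label
vectors, $A_u$ equals the common label with probability at least $7/12$.

\begin{lemma}[Accurate answers give reliable decisions]
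\label{lem:reliable}
Let $0<\gamma<1/2$ and $\rho=1-\gamma/(12h)$. For each $u$, let $q_u$ be a
$\{0,1\}$-valued function on base rows, and let $\widehat q_u$ be a number
computed from the summary. Both may depend on $K_u$. Suppose that, for both
constant label vectors and every row $i$,
\[
  \Prb[2q_u(X_i)-1\ne Q_u(X_i)]\le\frac\gamma{24},
  \qquad
  \Prb\Bigl[|\widehat q_u-q_u(X)|\le\frac12-\gamma\Bigr]\ge\frac23 .
\]
Set $A_u=1$ if $\widehat q_u>1/2$, and $A_u=-1$ otherwise. These decisions are
reliable.
\end{lemma}

\begin{proof}
By \eqref{eq:value}, $Q_u(X_i)$ differs from the label with probability at most
$h(1-\rho)/2=\gamma/24$. Hence $2q_u(X_i)-1$ differs from it with probability at
most $\gamma/12$. By Markov's inequality, with probability at least $11/12$ this
happens on less than a $\gamma$ fraction of the rows. In that case
$q_u(X)>1-\gamma$ for label $+1$, and $q_u(X)<\gamma$ for label $-1$. An estimate
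within $1/2-\gamma$ then lies on the correct side of $1/2$. Both events hold with
probability at least $2/3-1/12=7/12$.
\end{proof}

\section{One query reveals one sign per row}
\label{sec:simulation}

This section contains the only use of the security of the pad. Let $S_0$ be the
size of $M$ plus the largest size of a circuit $B_{u,K_u}$. Assume that
\begin{equation}\label{eq:size}
  S_0+C_0\,nhDL\le t,
\end{equation}
where $C_0\ge100$ is a sufficiently large absolute constant.

\begin{lemma}[Single-query simulation]
\label{lem:simulation}
Put $\Delta=2hD/t$. For each $u$ there is a function $F_u:\sgns^n\to[-1,1]$,
independent of $\sigma$, such that for every $\sigma$ and every value of $\xi_u$,
\begin{equation}\label{eq:simulation}
  \bigl|\E_\sigma[A_u\mid\xi_u]-F_u(s_{u,1},\ldots,s_{u,n})\bigr|\le\Delta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $u$, $\sigma$, and $\xi_u$, and order the $h(D-1)$ cells that are not
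selected. In experiment $j$, the columns $(y_{i,b,v})_{i\le n}$ of the first $j$
such cells are replaced by independent uniform signs. The decision is then
computed from the modified database with the same circuits. Experiment $0$ is the
real one.

Compare experiments $j-1$ and $j$, and let $(b,v)$ be the $j$th cell. Condition
on the masks, the coins of $M$, the keys and noise of all other cells, and the
uniform columns already introduced. These variables are independent of the tags
and of the key and noise of cell $(b,v)$. They include $K_u$, so they determine
the circuit $B_{u,K_u}$.

Hard-wire them into a circuit that takes a challenge $(r,z)$. It sets
$y_{i,b,v}=\mu_{i,b}z_i$, computes the other columns from $r$ and the hard-wired
values, runs $M$, and applies $B_{u,K_u}$. Building the database takes $O(nhDL)$
gates, so the circuit has size at most $t$ by \eqref{eq:size}. If
$z_i=\xi_i\phi_K(r_i)$, it performs experiment $j-1$. If $z$ is uniform, then so
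is $(\mu_{i,b}z_i)_i$, and it performs experiment $j$. Its output is a sign, so
the two expectations differ by at most $2/t$. Averaging over the conditioning and
summing over $j$ shows that the first and last experiments differ in expected
decision by at most $\Delta$.

In the last experiment, all unselected columns are uniform, and the selected
entries are
\[
  y_{i,b,u_b}=\mu'_{i,b}\,\phi_{K_{b,u_b}}(r_i),
  \qquad \mu'_{i,b}=\mu_{i,b}\,\xi_{i,b,u_b}.
\]
The vector $(\mu'_{i,b})_b$ is uniform among the sign vectors with product
$s_{u,i}$. These vectors are independent of each other, the tags, the keys, and
the uniform columns. The joint law of the database and $K_u$ therefore depends on
$(\sigma,\xi_u)$ only through $(s_{u,1},\ldots,s_{u,n})$. Let $F_u$ be the
expected decision under this law.
\end{proof}

\section{Orthogonal scores and the privacy bound}
\label{sec:scores}

Keep the setting of Section~\ref{sec:simulation}, and put $F=\avg_uF_u$. Privacy
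limits the influence of every row on $F$.

\begin{proposition}[Influence of one row]
\label{prop:influence}
If $M$ is $(\eps,\delta)$-differentially private, then for every $i$ and every
$\sigma$ with $\sigma_i=1$,
\begin{equation}\label{eq:influence}
  \partial_iF(\theta\sigma)
  \le e^\eps\bigl((1-\rho^2)D\bigr)^{-h/2}+\delta+\Delta .
\end{equation}
\end{proposition}

\begin{proof}
All expectations use the label vector $\sigma$. Define
\[
  T_u=\prod_{b=1}^h\frac{\xi_{i,b,u_b}-\rho}{1-\rho^2},
  \qquad Z=\avg_uA_uT_u .
\]
A sign $\xi$ of mean $\rho$ satisfies
\[
  \E[\xi(\xi-\rho)]=\E(\xi-\rho)^2=\E|\xi-\rho|=1-\rho^2 .
\]
Independence of the $h$ factors gives
\begin{equation}\label{eq:moments}
  \E T_u=0,\qquad \E[T_us_{u,i}]=1,\qquad \E|T_u|=1,\qquad
  \E T_u^2=(1-\rho^2)^{-h}.
\end{equation}
If $u\ne u'$, choose $b$ with $u_b\ne u'_b$. The centered factor
$\xi_{i,b,u_b}-\rho$ occurs once in $T_uT_{u'}$ and is independent of the other
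factors. Hence
\begin{equation}\label{eq:orthogonal}
  \E[T_uT_{u'}]=0\qquad(u\ne u').
\end{equation}

We first bound $\E Z$ from below. Write $F_u(s)=U_u(s)+s_i\,\partial_iF_u(s)$,
where neither $U_u$ nor $\partial_iF_u$ depends on $s_i$. The pair
$(T_u,s_{u,i})$ is independent of $(s_{u,j})_{j\ne i}$. With
$s_u=(s_{u,j})_{j\le n}$, the first two identities in \eqref{eq:moments} give
\[
  \E[T_uF_u(s_u)]=\E[\partial_iF_u(s_u)]=\partial_iF_u(\theta\sigma).
\]
The score $T_u$ is a function of $\xi_u$. Lemma~\ref{lem:simulation} and
$\E|T_u|=1$ therefore show that $\E[A_uT_u]$ is within $\Delta$ of this value.
Averaging over $u$ yields
\begin{equation}\label{eq:lower}
  \E Z\ge\partial_iF(\theta\sigma)-\Delta .
\end{equation}

For the upper bound, let $X'$ be $X$ with row $i$ replaced by a fixed base row.
Put $A'_u=B_{u,K_u}(M(X'))$ and $Z'=\avg_uA'_uT_u$. The family $(A'_u)_u$ is
independent of the noise signs of row $i$, which determine all the scores. By
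\eqref{eq:moments} and \eqref{eq:orthogonal},
\begin{equation}\label{eq:innocent}
  \E(Z')^2=D^{-2h}\sum_u\E T_u^2=\bigl((1-\rho^2)D\bigr)^{-h}.
\end{equation}

Now condition on the tags, keys, masks, and noise. Then $X$ and $X'$ are fixed
neighboring databases, and
\[
  g(\omega)=\max\Bigl\{0,\ \avg_uB_{u,K_u}(\omega)\,T_u\Bigr\}
\]
is a fixed function of the summary $\omega$ with values between $0$ and
$\avg_u|T_u|$. Apply Lemma~\ref{lem:dp} to $g$ and remove the conditioning. Since
$\E|T_u|=1$, we obtain
\[
  \E Z\le\E g(M(X))\le e^\eps\,\E|Z'|+\delta .
\]
Combining this with \eqref{eq:lower}, \eqref{eq:innocent}, and the
Cauchy--Schwarz inequality proves \eqref{eq:influence}.
\end{proof}

Summing the influences bounds the ability of the summary to detect the labels.

\begin{theorem}[Tracing bound]
\label{thm:tracing}
If \eqref{eq:size} holds and $M$ is $(\eps,\delta)$-differentially private, then
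\begin{equation}\label{eq:tracing}
  \avg_u\bigl(\E_+A_u-\E_-A_u\bigr)
  \le 2n\Bigl(e^\eps\bigl((1-\rho^2)D\bigr)^{-h/2}+\delta\Bigr)
      +\frac{8nhD}{t}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\sigma^{(i)}$ have entries $+1$ in its first $i$ coordinates and $-1$ in the
rest. Taking expectations in \eqref{eq:simulation} shows that $\E_\sigma A_u$ is
within $\Delta$ of $F_u(\theta\sigma)$. By multilinearity, the left side of
\eqref{eq:tracing} is at most
\[
  2\Delta+F(\theta\sigma^{(n)})-F(\theta\sigma^{(0)})
  =2\Delta+2\theta\sum_{i=1}^n\partial_iF(\theta\sigma^{(i)}).
\]
Apply Proposition~\ref{prop:influence} to each term. Then use $\theta\le1$ and
$2\Delta+2n\Delta\le4n\Delta=8nhD/t$.
\end{proof}

\begin{corollary}
\label{cor:criterion}
Suppose that \eqref{eq:size} holds, that $M$ is
$(\log d,\,1/(10n))$-differentially private, and that
\begin{equation}\label{eq:many}
  nd\,\bigl((1-\rho^2)D\bigr)^{-h/2}\le\frac1{100}.
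\end{equation}
Then the decisions are not reliable.
\end{corollary}

\begin{proof}
Reliable decisions satisfy $\E_+A_u\ge1/6$ and $\E_-A_u\le-1/6$, so the left side
of \eqref{eq:tracing} would be at least $1/3$. Condition \eqref{eq:size} implies
$nhD/t\le1/100$. The right side is thus at most $0.02+0.2+0.08<1/3$.
\end{proof}

\section{Parameter choices and proof of the main theorem}
\label{sec:main}

Fix $c$, and set
\begin{equation}\label{eq:parameters}
  h=4c+5,\qquad \lambda=D=\lfloor\sqrt d\rfloor,\qquad
  \gamma=\frac14,\qquad \rho=1-\frac\gamma{12h}.
\end{equation}
Lemma~\ref{lem:stretch} gives a generator $G$ with seed length $\lambda$, at
least $\lambda^{3c}$ outputs, and locality $\ell$ depending only on $c$ and the
constants in (A). For large $d$ we have $\lambda^{3c}\ge d^c$. We prove
Theorem~\ref{thm:main} with
\[
  \alpha=2^{-h(\ell+2)-2}.
\]
Suppose that a weakly private, $\alpha$-accurate mechanism has $n\le d^c$ rows
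and cost at most $d^C$, where $d$ is large.

\paragraph{The pad.}
Write the $i$th output of the generator as
$G(K)_i=P_i(K_{j_{i,1}},\ldots,K_{j_{i,\ell}})$. The tag $r_i$ is deterministic.
It begins with $\ell$ groups of $\lambda$ attributes, where group $a$ has $+1$ in
position $j_{i,a}$ and $-1$ elsewhere. It ends with the truth table of $P_i$.

A key $K$ is a uniform seed. Given a tag, the function $\phi_K$ sets $z_a=1$ if
group $a$ has a $+1$ in some position $j$ with $K_j=1$, and $z_a=-1$ otherwise.
It returns the entry of the truth table indexed by $(z_1,\ldots,z_\ell)$. Thus
$\phi_K(r_i)=G(K)_i$, and the pad has size $O(\lambda)$.

Multiplying a pseudorandom string by independent noise leaves it pseudorandom,
because the noise can be hard-wired into a distinguisher. The pad is therefore
$(d^{C'},\rho)$-secure for every constant $C'$ and all large $d$. A base row has
$\ell\lambda+2^\ell+hD\le d$ attributes. We encode it by appending constants.

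\paragraph{The queries.}
For a key $K$, a group $a$, and a sign $z$, the equality $K_{j_{i,a}}=z$ holds if
and only if
\begin{equation}\label{eq:conjunction}
  \text{group $a$ of $r_i$ equals $-1$ in every position $j$ with $K_j\ne z$}.
\end{equation}
Fix $u$ and $K_u$. Choose a value for each of the $h\ell$ seed bits that the $h$
selected keys would supply to a row's predicate. By \eqref{eq:conjunction}, one
marginal tests whether a row of $X$ has these values.

On the rows that pass the test, $Q_u$ is the product of $h$ specified entries of
the truth table and the $h$ selected entries of $y$. Splitting by the values of
these attributes gives at most $2^{2h}$ marginals, and $Q_u$ is constant on the
rows of $X$ that satisfy any one of them. Over all choices, every row of $X$
satisfies exactly one of the resulting marginals. Consequently, on the rows of
$X$, the function $q_u=\ind[Q_u=1]$ is a sum of at most $2^{h(\ell+2)}$ marginals
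determined by $u$ and $K_u$.

Let $\widehat q_u$ be the sum of the mechanism's answers to these marginals. With
probability at least $2/3$, it is within $2^{h(\ell+2)}\alpha=1/4$ of $q_u(X)$.
By Lemma~\ref{lem:reliable}, comparing it with $1/2$ gives reliable decisions.

\paragraph{The contradiction.}
Each circuit $B_{u,K_u}$ evaluates a constant number of hard-wired marginals, so
$S_0=O(d^C)$. Condition \eqref{eq:size} holds for a sufficiently large constant
$C'$. Since $h$ and $\rho$ are constants,
\[
  nd\,\bigl((1-\rho^2)D\bigr)^{-h/2}=O\bigl(d^{\,c+1-h/4}\bigr)=O(d^{-1/4}),
\]
which gives \eqref{eq:many} for large $d$. This contradicts
Corollary~\ref{cor:criterion} and proves Theorem~\ref{thm:main}. \qed

\section{Parities and halfspaces at every nontrivial error}
\label{sec:const}

We now prove Theorem~\ref{thm:const}. Suppose that a weakly private mechanism of
cost at most $d^c$ is $(1/2-\gamma)$-accurate for the workload in question, so
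that $n\le d^c$. In each part $h$ is a constant, $\rho=1-\gamma/(12h)$, and the
pad is $\phi_K=\chi_K$ with noise rate $\eta=(1-\rho)/2$. Let $J_u\subseteq[m]$
be the symmetric difference of the $h$ selected keys. Then \eqref{eq:query}
becomes
\begin{equation}\label{eq:parity}
  Q_u(r,y)=\chi_{J_u}(r)\prod_{b=1}^hy_{b,u_b}.
\end{equation}

\subsection{Parities}

Take $h=4c+5$ and $m=D=\lfloor\sqrt d\rfloor$. A base row has $m+hD\le d$
attributes, and we append constants. By \eqref{eq:parity}, $q_u=\ind[Q_u=1]$ is a
parity query. The mechanism's answer to it gives reliable decisions by
Lemma~\ref{lem:reliable}.

Here $S_0=O(d^c)$ and $nhDL=O(d^{c+1})$, so \eqref{eq:size} holds with
$t=m^{2c+4}$ for large $d$. Condition \eqref{eq:many} holds as in
Section~\ref{sec:main}. Assumption (B) makes the pad $(t,\rho)$-secure,
contradicting Corollary~\ref{cor:criterion}. This proves part (i).

Under (C), there is a constant $\ell$, depending only on $\eta$ and $c$, for
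which keys of size $\ell$ give the same security. The parity in \eqref{eq:parity}
then has width at most $k=h(\ell+1)$. This proves part (ii).

\subsection{Majorities}

Let $\kappa>1/2$ be as in (D), and set
\[
  \zeta=\frac\gamma{48},\quad
  h=\left\lceil\frac{4(2c+4)^2}{\zeta}\right\rceil,\quad
  D=\bigl\lceil d^{(2c+4)/h}\bigr\rceil,\quad
  m=\bigl\lceil((c+2)\log_2d)^{1/\kappa}\bigr\rceil .
\]
The pad is $(t,\rho)$-secure with $t=d^{c+2}$. Because $\kappa>1/2$,
\begin{equation}\label{eq:small}
  2^{O(\sqrt m\log m)}=d^{o(1)}.
\end{equation}

Fix $u$ and condition on the keys. In a row of $X$, the tag bits indexed by $J_u$
are independent uniform signs. The $h$ selected entries of $y$ are uniform and
pairwise independent, because any $h-1\ge2$ of the masks are independent and
uniform. Apply Lemma~\ref{lem:sign} to these two groups of variables and multiply
the resulting polynomials. The product $P_u(r,y)$ has integer coefficients and is
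determined by $u$ and $K_u$. By \eqref{eq:parity},
\begin{equation}\label{eq:agree}
  \Prb[\operatorname{sign}P_u(X_i)\ne Q_u(X_i)]\le2\zeta=\frac\gamma{24}.
\end{equation}
The polynomial never vanishes on sign vectors. It has degree at most
$\sqrt{m/\zeta}$ in $r$ and at most $\sqrt{h/\zeta}$ in $y$. By \eqref{eq:small},
its coefficients are bounded in absolute value by an integer $W=d^{o(1)}$ that
does not depend on $u$ or the keys.

Encode a base row by listing $W$ copies of every multilinear monomial that obeys
these degree bounds, including the constant monomial. The number of attributes is
at most
\[
  W\,(m+1)^{\sqrt{m/\zeta}}\,(hD+1)^{\sqrt{h/\zeta}}
  \le d^{\,o(1)+(2c+4)/\sqrt{h\zeta}}\le d^{1/2+o(1)}.
\]
We append constants to reach $d$ attributes. Now $P_u$ is the inner product of
the encoded row with a vector in $\{-1,0,1\}^d$. Hence $q_u=\ind[P_u>0]$ is a
majority query. By \eqref{eq:agree} and Lemma~\ref{lem:reliable}, the mechanism's
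answers give reliable decisions.

Encoding the database takes $O(ndm)$ gates. Thus $S_0+C_0nhDL=d^{c+1+o(1)}$, and
\eqref{eq:size} holds. Finally,
\[
  nd\,\bigl((1-\rho^2)D\bigr)^{-h/2}=O\bigl(d^{c+1}\cdot d^{-(c+2)}\bigr),
\]
which gives \eqref{eq:many}. Corollary~\ref{cor:criterion} is contradicted, and
part (iii) follows. \qed

\section{The exponent for marginals of bounded width}
\label{sec:exponent}

To prove Theorem~\ref{thm:exponent}, we use the fact that the $h$ parity pads
merge into one in \eqref{eq:parity}. The tag and the table then contribute
additively to the width of a query. Take the parity pad with $\rho=1/2$, and set
\[
  h=\lfloor k/2\rfloor,\qquad \ell=\lceil k/2\rceil,\qquad
  D=\lfloor\sqrt d\rfloor,\qquad \theta=2^{-h}.
\]
Let a weakly private, $8^{-k}$-accurate mechanism have cost $S$, and suppose that
$S<\min\{c_0\sqrt t,\,d^{k/12}\}$. Since $S\ge d$, this forces $k>12$, so
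$h\ge3$. Lemma~\ref{lem:counts} gives $n\ge8^k/2$. In particular $2^k\le S$.

Split the tag into $\ell$ pieces of $\lfloor\frac12\log_2d\rfloor$ bits. Encode a
base row by listing all parities of each piece, including the empty one, followed
by $y$. This uses at most $\ell\sqrt d+h\sqrt d\le d$ attributes, and we append
constants. By \eqref{eq:parity}, $Q_u$ is a product of $k$ distinct attributes:
one for each piece and one for each block.

It follows that $Q_u$ is a signed sum of $2^k$ marginals of width $k$. With
probability at least $2/3$, the same signed sum of the mechanism's answers
estimates $\frac1n\sum_is_{u,i}$ within $2^k8^{-k}\le\theta/2$. For a constant
label vector, this average has mean $\pm\theta$ and variance at most $1/n$. By
Chebyshev's inequality, it deviates from its mean by $\theta/2$ or more with
probability at most
\[
  \frac4{n\theta^2}\le\frac{8\cdot2^k}{8^k}\le\frac1{12}.
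\]
The sign of the estimate is therefore a reliable decision.

It remains to check the two conditions of Corollary~\ref{cor:criterion}. Encoding
takes $O(nd\log d)$ gates, and a decision circuit has size $O(2^kS)$. Also
$hD\le d$, $L=O(m)=O(d)$, and $nd\le S$. The left side of \eqref{eq:size} is thus
$O(S^2)$, which is at most $t$ if $c_0$ is small enough. Since $n\le t$, the pad
is $(t,1/2)$-secure.

For large $d$ we have $\frac34D\ge d^{0.45}$, and $h\ge0.4k$. Hence
\[
  nd\,\bigl(\tfrac34D\bigr)^{-h/2}\le d^{\,k/12-0.09k}=d^{-k/150}\le\frac1{100}
\]
when $d\ge d_0$. Corollary~\ref{cor:criterion} is contradicted, and
Theorem~\ref{thm:exponent} follows. \qed

\section{Discussion and limitations}

The three main theorems are conditional on the stated cryptographic hardness. In
Theorem~\ref{thm:main}, the error $\alpha$ depends on the exponent $c$. We do not
exclude a mechanism of cost $d^{f(\alpha)}$ for the marginals, where $f$ grows as
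$\alpha\to0$. In particular, it remains open whether every individual cell can be
released within $0.01$ in polynomial time. Theorem~\ref{thm:const} does cover
such fixed errors for parities, for halfspaces, and for tables measured in total
variation.

The proofs require the summary to be computed before the queries are known. A
mechanism that is handed the list of functions $Q_u$ learns enough about the keys
to break the construction. Our results therefore do not apply to a short explicit
list of marginals or to interactive mechanisms. They also leave open the number
of rows needed for width $k$ when time $d^{O(k)}$ is allowed, the setting of
\cite{DNT15}.

The restriction on $\delta$ cannot be removed. Publishing $O(d/\alpha^2)$
randomly chosen rows is efficient and $\alpha$-accurate for all three workloads,
and it is $(0,\delta)$-differentially private with $\delta=O(d/(\alpha^2n))$.

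\section{Conclusion}

A number of rows quadratic in $d$ suffices to release marginals, parities, or
majorities under pure differential privacy. Under standard assumptions, no
polynomial number suffices for a polynomial-time mechanism with vanishing error,
even with far weaker privacy. The proof rests on one inequality, the tracing
bound \eqref{eq:tracing}. It applies to any pad, and so gives a general way to
turn pseudorandom functions computed by simple queries into hardness of private
release for products of those queries.

\appendix
\section{Supporting lemmas}
\label{app}

\subsection{Privacy and bounded functions}

\begin{lemma}
\label{lem:dp}
Let $M$ be $(\eps,\delta)$-differentially private, let $x,x'$ differ in one row,
and let $g$ take values in $[0,H]$. Then
$\E g(M(x))\le e^\eps\,\E g(M(x'))+\delta H$.
\end{lemma}

\begin{proof}
Apply the privacy inequality to the event $\{g>a\}$ and integrate over
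$a\in[0,H]$.
\end{proof}

\subsection{Local generators of any polynomial stretch}

\begin{lemma}
\label{lem:stretch}
Assume \textup{(A)}. For every $p\ge1$ there are a constant $\ell$ and generators
with $\lambda$ inputs, at least $\lambda^p$ outputs, and locality at most $\ell$,
whose output is $\lambda^C$-indistinguishable from uniform for every $C$ and all
large $\lambda$.
\end{lemma}

\begin{proof}
Choose $j$ with $(1+\tau)^j\ge p$. Put $\lambda_0=\lambda$ and
$\lambda_{i+1}=\lceil\lambda_i^{1+\tau}\rceil$, and compose
$G_{\lambda_0},\ldots,G_{\lambda_{j-1}}$. The composition has at least
$\lambda^p$ outputs and locality at most $\ell_0^j$. All the lengths and circuit
sizes involved are polynomial in $\lambda$. Replace the output of each stage in
turn by a uniform string. A polynomial-size circuit that detects one replacement
with inverse-polynomial advantage, composed with the later stages, contradicts
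(A) for that stage.
\end{proof}

\subsection{A sign polynomial for typical parities}

\begin{lemma}
\label{lem:sign}
Let $p\ge0$ be an integer and $0<\zeta\le1$. There is a multilinear polynomial
$P$ in $p$ variables, with integer coefficients and degree at most
$\sqrt{p/\zeta}$, that has no zero on $\sgns^p$ and satisfies
\[
  \Prb\Bigl[\operatorname{sign}P(z)\ne\prod_jz_j\Bigr]\le\zeta
\]
whenever $z_1,\ldots,z_p$ are pairwise independent uniform signs. For $p\ge1$,
the absolute values of its coefficients sum to at most
$(2p/\zeta)^{\sqrt{p/\zeta}}$.
\end{lemma}

\begin{proof}
For $p=0$ take $P=1$. Otherwise let $N=(p-\sum_jz_j)/2$ be the number of negative
coordinates. Put $R=\frac12\sqrt{p/\zeta}$, $N_0=\lceil p/2-R\rceil$, and
$N_1=\lfloor p/2+R\rfloor$. Define
\[
  P(z)=(-1)^{N_0}\prod_{a=N_0}^{N_1-1}(2a+1-2N),
\]
and reduce it using $z_j^2=1$. There are at most $2R$ factors, and each is an odd
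integer on $\sgns^p$. If $N_0\le N\le N_1$, exactly $N-N_0$ of them are negative,
so $P$ has sign $(-1)^N=\prod_jz_j$. Since $N$ has mean $p/2$ and variance $p/4$,
it leaves this range with probability at most $p/(4R^2)=\zeta$.

Each factor equals $(2a+1-p)+\sum_jz_j$. The absolute values of its coefficients
sum to at most $2R+p\le2p/\zeta$. This sum is submultiplicative and does not
increase under the reduction.
\end{proof}

\subsection{Exact counts are not private}

\begin{lemma}
\label{lem:counts}
Let $d\ge3$. A weakly private mechanism that is $\alpha$-accurate for the
marginals of width one has $n\ge1/(2\alpha)$.
\end{lemma}

\begin{proof}
Suppose that $\alpha<1/(2n)$, and fix the first $n-1$ rows. For $z\in\sgns^d$,
let $E_z$ be the set of summaries that answer all marginals of width one within
$\alpha$ for the database whose last row is $z$. Different values of $z$ change
some answer by $1/n$, so the sets $E_z$ are disjoint. Each has probability at
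least $2/3$ on its own database. By weak privacy, each has probability at least
$(2/3-1/10)/d>1/(2d)$ on any one of these databases. This forces $2^d<2d$, which
is false.
\end{proof}

\end{document}
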